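\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2.5cm,right=2cm,bottom=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{suarez}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\graph}{\operatorname{graph}}
\newcommand{\Fl}{\operatorname{Fl}}

\title{Exact Lagrangian cobordism and the plus construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove, in every dimension $\dim(W)>5$, the conjecture of Biran and Cornea that exact Lagrangian cobordisms $(W;L_0,L_1)$ are suspensions: the two ends need not even be homotopy equivalent. For $\dim(W)\geq 8$, the spin cobordisms with one $\pi_1$-injective end that occur as exact Lagrangian cobordisms are precisely the plus constructions. We also show that Su\'arez's pseudo-isotopy theorem fails without its spin hypothesis.
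\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $(M,d\lambda)$ be an exact tame symplectic manifold. We give $T^*[0,1]=[0,1]\times\R$ coordinates $(t,\tau)$ and the one-form $\tau\,dt$. Cobordisms are smooth and compact, and they and their two ends are connected.

\begin{definition}[{\cite{BC}}]
An \emph{exact Lagrangian cobordism} $(W;L_0,L_1)$ in $M$ is a cobordism embedded in $T^*[0,1]\times M$ as an exact Lagrangian, which for $i=0,1$ agrees near $t=i$ with $\{\tau=0\}\times L_i$, where $L_i\subset M$ is a closed Lagrangian submanifold.
\end{definition}

The notion goes back to Arnold \cite{Ar}. The basic examples are the suspensions of Hamiltonian isotopies, and these are diffeomorphic to products. Biran and Cornea \cite{BC} showed that Floer theory strongly restricts the topology of a cobordism, and they expected that there are no further exact examples (see \cite[Section 1]{Su}).

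\begin{conjecture}[Biran--Cornea]
Up to Hamiltonian isotopy, the suspensions are the only exact Lagrangian cobordisms.
\end{conjecture}

Tanaka \cite{Ta} proved that exact cobordisms in simply connected cotangent bundles are h-cobordisms. For general $M$ the main evidence is the following result.

\begin{suarez}[Su\'arez \cite{Su}]
An orientable, spin, exact Lagrangian cobordism with $\dim(W)>5$ is diffeomorphic to a product, provided that both maps $\pi_1(L_i)\to\pi_1(W)$ are isomorphisms.
\end{suarez}

The version quoted in \cite[Theorem 1.4]{BS} also assumes that the Maslov class vanishes. This makes no difference here, because all our examples have vanishing Maslov class.

Barraud and Su\'arez \cite{BS} proved that the maps $\pi_1(L_i)\to\pi_1(W)$ are always surjective. They showed that these maps are injective when $\pi_2(M,L_i)=0$, and left injectivity open in general. Haug \cite{Ha} constructed monotone cobordisms that are not products, but they are not exact. Related rigidity results are in \cite{AK,Ki}. The recent counterexample to the nearby Lagrangian conjecture \cite{O1} is diffeomorphic to the zero section, so it concerns a different kind of failure.

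We show that injectivity fails, and with it the conjecture, in the whole range of dimensions of Su\'arez's theorem.

\begin{maintheorem}
For every $n\geq5$ there is an orientable, spin, exact Lagrangian cobordism $(W;L_0,L_1)$ of dimension $n+1$ in a Weinstein manifold $M^{2n}$, such that $W$ and $L_1$ are simply connected and $L_0$ is not. In particular, the conjecture of Biran and Cornea is false.
\end{maintheorem}

The next two theorems describe what replaces the product structure. The first drops the hypothesis on $\pi_1$ at one end and gives a complete answer. The second drops it at both ends and determines the fundamental groups.

\begin{theorem}\label{thm:class}
Let $(W;L_0,L_1)$ be an orientable and spin smooth cobordism with $\dim(W)\geq8$, such that $\pi_1(L_1)\to\pi_1(W)$ is injective. Then $W$ is diffeomorphic to an exact Lagrangian cobordism with vanishing Maslov class in some Weinstein manifold if and only if $L_1\hookrightarrow W$ is a simple homotopy equivalence.
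\end{theorem}

\begin{theorem}\label{thm:groups}
A diagram $G_0\to\pi\leftarrow G_1$ of finitely presented groups is the diagram of fundamental groups of an orientable, spin, exact Lagrangian cobordism with vanishing Maslov class in some Weinstein manifold if and only if both maps are surjective with perfect kernel.
\end{theorem}

In both theorems, necessity comes from the Floer theory of \cite{Su}, and the new part is sufficiency. The spin hypothesis of Su\'arez's theorem cannot be removed either.

\begin{theorem}\label{thm:spin}
Let $L$ be a closed connected manifold of dimension $n\geq9$ whose universal cover is not spin. Let $D$ be an $e\times e$ matrix over $\Z[\pi_1L]$ with $D\equiv I \pmod 2$. Then there is an exact Lagrangian cobordism $(W;L,L')$ in a Weinstein manifold such that both inclusions are isomorphisms on $\pi_1$, and $W$ is built on $L$ from $e$ handles of index $2$ and $e$ handles of index $3$ with boundary matrix $D$.
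\end{theorem}

\begin{corollary}\label{cor:spin}
In each dimension $\dim(W)\geq10$ there are
\begin{enumerate}
\item simply connected exact Lagrangian cobordisms with simply connected ends and $H_2(W,L_0;\Z)\cong\Z/d$, for any odd $d$;
\item orientable exact Lagrangian h-cobordisms with non-zero Whitehead torsion.
\end{enumerate}
\end{corollary}

Two questions remain open. When neither end is $\pi_1$-injective, we realize only those cobordisms that split into two plus constructions on a common hypersurface (Theorem \ref{thm:plus}), and we do not prove that this is the general case. We also do not decide whether an exact cobordism that is diffeomorphic to a product must be a suspension.

Several ingredients are borrowed. Attaching handles by moving the cusp edge of a front is a form of Legendrian ambient surgery \cite{BST,DR}. The rescaling that makes the trace of a Legendrian isotopy embedded is that of \cite{EG,Ch}. The role of stable Morse theory in Lagrangian intersections is studied in \cite{EG,La}, and Damian \cite{Da} showed that stabilization can lower the Morse number. In \cite{O2}, stabilized Morse functions are inserted in extra directions to produce Hamiltonian diffeomorphisms with few fixed points. Theorem \ref{thm:spin} was suggested by Rezchikov's twisted coefficients for non-spin Lagrangians \cite{Re}. The point of the present paper is that the double points created by handle attachment come with spare directions, in which a linear shear changes the sign of the stabilizing quadratic form. After this change they can be cancelled.

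The paper is organized as follows. In Section \ref{sec:criterion} we reduce the construction of exact cobordisms to the problem of displacing one graph from the zero section. In Section \ref{sec:morse} we solve that problem by stable Morse theory and prove the Main Theorem. Section \ref{sec:plus} treats the plus construction and contains the proofs of Theorems \ref{thm:class} and \ref{thm:groups}. Finally, Section \ref{sec:spin} deals with signs and proves Theorem \ref{thm:spin}.

\section{Exact cobordisms from displaceable graphs}\label{sec:criterion}
In this section we give a criterion for a handle attachment to be realized by an embedded exact Lagrangian cobordism. Weinstein manifolds are complete and of finite type, and $\Fl^c$ denotes the Liouville flow.

\subsection{Setting and main result of the section}
Fix a cobordism $(Z;Y,Y')$ of dimension $m$ and an integer $k\geq1$, and put $n=m+k$. Let $L$ be a closed connected $n$-manifold with an embedding $Y\times D^{k+1}\subset L$. We want to realize the cobordism
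\[
W(L,Z)=(L\times[0,1])\cup_{Y\times D^{k+1}\times\{1\}}(Z\times D^{k+1}).
\]
It has one $j$-handle on $L$ for each $j$-handle of $Z$ on $Y$.

Let $Z^\circ$ be $Z$ with infinite collars attached. Choose a proper Morse function $g:Z^\circ\to\R$ with $Z=g^{-1}[-1,0]$ and $Y=g^{-1}(0)$, whose critical points lie in the interior of $Z$. We identify $g^{-1}[0,\infty)$ with $Y\times[0,\infty)$, so that $g$ is the second coordinate $r$. The function $-g$ describes the handles of $Z$ on $Y$.

Put $B=Z^\circ\times\R^k$, with points $(q,x)$ and cotangent coordinates $(p,\xi)$. In $T^*B$ consider
\[
S_-=\text{the zero section},\qquad S_+=\graph d(g-|x|^2).
\]
For a function $h$ on $B$ with $0$ as a regular value, define
\begin{equation}\label{eq:cusp}
\Lambda_h=\{(b,s)\in B\times\R : s^2=h(b)\}\longrightarrow T^*B,\qquad (b,s)\mapsto(b,s\,dh_b).
\end{equation}
This is an exact Lagrangian immersion with primitive $\frac23s^3$. Over $\{h>0\}$ it consists of the graphs of $\pm d(\frac23h^{3/2})$. Its double points lie over the critical points of $h$ with positive value. In particular, for $h_0=g-|x|^2$ it is an embedding of $\Lambda_{h_0}\cong Y\times\R^{k+1}$.

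\begin{definition}\label{def:model}
A \emph{model} for $(L,Z)$ is an exact symplectic manifold $X$ containing $T^*B$, with its canonical one-form, as an open subset, such that:
\begin{enumerate}
\item the functions $g$ and $x$ extend continuously to $X$;
\item there is a Weinstein manifold $M$ containing $L$ as an exact Lagrangian, and for each $T>0$ an exact symplectic embedding of $\{g>-T\}\subset X$ in $M$, under which $L$ pulls back to $\Lambda_{h_0}$ and $\Lambda_{h_0}$ is the given tubular neighborhood of $Y$ in $L$.
\end{enumerate}
\end{definition}

The main theorem of this section is the following.

\begin{theorem}\label{thm:criterion}
Let $X$ be a model for $(L,Z)$. Suppose that a compactly supported Hamiltonian isotopy $\{\Phi_\mu\}_{\mu\in[0,1]}$ of $X$ satisfies $\Phi_1(S_+)\cap S_-=\emptyset$. Then $W(L,Z)$ is diffeomorphic, relative to $L$, to an exact Lagrangian cobordism in $M$ starting at $L$.
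\end{theorem}

\subsection{The standard model}
\begin{lemma}\label{lem:model}
The manifold $X=T^*B$ is a model for $(L,Z)$. Given two cobordisms $Z_0,Z_1$ with disjoint embeddings $Y_i\times D^{k+1}\subset L$, the same pair $(M,L)$ can be used for both.
\end{lemma}

\begin{proof}
We first recall a standard construction (compare \cite{EGL}). Let $\widehat X$ be a Weinstein manifold and $\Lambda\subset\widehat X$ a properly embedded Lagrangian that is invariant under the Liouville flow. Suppose that the part of $\Lambda$ in a defining Weinstein domain is identified with a compact codimension zero submanifold of $L$.

Build the rest of $L$ by handles. Each of them is attached along a framed sphere in the Legendrian boundary of the part already built, and so determines a Weinstein handle \cite{CE}. That handle contains an invariant Lagrangian $D^j\times D^{n-j}$ which extends the Lagrangian. After all attachments and completion we have a Weinstein manifold $M\supset L$ with $\lambda|_L=0$. The Liouville flow embeds $\widehat X$ in $M$ as an open subset, and $L\cap\widehat X=\Lambda$.

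Now regard $Z^\circ$ as an open subset of the double $\widehat Z$ of $Z$. Apply the construction to
\[
\widehat X=T^*\widehat Z\times\C^k,\qquad \Lambda=N^*Y\times\R^k\cong Y\times\R^{k+1},
\]
where $N^*Y$ is the conormal bundle and $\C^k=T^*\R^k$ has the radial Liouville field. This gives an exact embedding $T^*B\subset M$ with $L\cap T^*B=\Lambda$.

It remains to change coordinates. Let $V$ be a complete vector field on $Z^\circ$ equal to $\partial_r$ on $Y\times[0,\infty)$, and put $u=\langle p,V\rangle$. The Hamiltonian $\frac13u^3+u|x|^2$ has a complete flow on $T^*B$, since $u$ and $x$ are conserved. Over $Y\times[0,\infty)$ its time-one map is
\begin{equation}\label{eq:straighten}
(r,p_r,x,\xi)\mapsto(r+p_r^2+|x|^2,\;p_r,\;x,\;\xi-2p_rx).
\end{equation}
It takes $\Lambda=\{r=0,\,p_Y=0,\,\xi=0\}$ to $\Lambda_{h_0}$, with $s=p_r$. For two cobordisms, use the disjoint union of the two manifolds $\widehat X$.
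\end{proof}

\begin{remark}\label{rem:maslov}
The Lagrangian $\Lambda$ has vanishing Maslov class with respect to the natural trivialization of the squared determinant line of $T\widehat X$. Since $M$ is homotopy equivalent to $\widehat X\cup_\Lambda L$, this trivialization extends to $M$ in such a way that $L$ has vanishing Maslov class. The same holds for the model in Section \ref{sec:spin}. In all our examples $H^1(W;\Z)\to H^1(L;\Z)$ is injective, so the Maslov class of $W$ vanishes too.
\end{remark}

\subsection{Removing double points by rescaling}
Let $(t,\tau,\iota):W\to T^*[0,1]\times M$ be an exact Lagrangian immersion with primitive $z$, so that $dz=\tau\,dt+\iota^*\lambda$. Two distinct points $w,w'\in W$ form a \emph{vertical pair} if they have the same image under $(t,\iota)$.

\begin{lemma}\label{lem:rescale}
Suppose that near $t=0$ and $t=1$ the immersion is the product of $\{\tau=0\}$ with an embedded Lagrangian. Suppose also that there is $C>0$ such that every vertical pair satisfies
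\begin{equation}\label{eq:vertical}
z(w)\neq z(w'),\qquad \frac{\tau(w)-\tau(w')}{z(w)-z(w')}>-C.
\end{equation}
Then $W$ embeds as an exact Lagrangian cobordism, with the same end at $t=0$.
\end{lemma}

\begin{proof}
There are no vertical pairs with $t$ outside some interval $[\delta,1-\delta]$. Choose $c(t)$ equal to $0$ near $0$, constant near $1$, and with $c'=C$ on this interval. Put
\[
\tilde\tau=e^{c}(\tau+c'z),\qquad\tilde\iota=\Fl^{c(t)}\circ\,\iota,\qquad\tilde z=e^cz .
\]
We have $\tilde\iota^*\lambda=e^c\iota^*\lambda$, and hence $d\tilde z=\tilde\tau\,dt+\tilde\iota^*\lambda$. The map $(t,\tilde\tau,\tilde\iota,\tilde z)$ is obtained from $(t,\tau,\iota,z)$ by a diffeomorphism of the target, so it is a Legendrian immersion. Therefore $(t,\tilde\tau,\tilde\iota)$ is an exact Lagrangian immersion, and it has the required form near the ends. A double point would be a vertical pair on which $\tau+Cz$ takes equal values, and \eqref{eq:vertical} excludes this.
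\end{proof}

A family $(\iota_t,z_t)$ of exact Lagrangian immersions of a closed manifold has a \emph{trace}, given by $\tau=\partial_tz_t-\lambda(\partial_t\iota_t)$. Its vertical pairs form a compact set. So \eqref{eq:vertical} holds for some $C$ as soon as $z_t$ separates the two branches at every double point of every $\iota_t$. Such a family is a \emph{Legendrian isotopy}.

\subsection{Proof of Theorem \ref{thm:criterion}}
Choose $R>1$ such that the support of $\Phi$ lies in $X_R=\{|g|<R,\ |x|<R\}$. Let $f_\mu$ be the primitive of $\Phi_\mu(S_+)$ that equals $g-|x|^2$ outside this support. Choose $T>R+R^2+1$ such that $|f_\mu|<T$ on $\Phi_\mu(S_+)\cap X_R$ for all $\mu$.

We modify $L$ inside a compact subset of $\{g>-T-1\}$, regarded as a subset of $M$. The one-forms of $X$ and $M$ differ there by the differential of a function. This does not affect \eqref{eq:vertical}, so we compute primitives in $X$. Each of the following families is reparametrized to be stationary near its endpoints.

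\smallskip
\textbf{Step 1.} \emph{Attaching the handles.}
Let $\chi:\R\to[0,1]$ equal $1$ on $(-\infty,R]$ and $0$ near $+\infty$, with $|\chi'|<1/T$. For $t\in[0,T]$ put
\[
h_t=g+t\chi(g)-|x|^2 .
\]
The critical set of $h_t$ is $\Crit(g)\times\{0\}$, and $0$ is a regular value of $h_t(b)$ as a function of $(t,b)$. Apply \eqref{eq:cusp} to this function on $[0,T]\times B$. The result is an exact Lagrangian immersion with $\tau=s\,\partial_th_t$ and $z=\frac23s^3$. Outside a compact set it is $[0,T]\times\Lambda_{h_0}$, so we can complete it by the product on the rest of $L$.

Where $g\leq R$, this manifold is parametrized by $(q,x,s)$, and
\[
t=s^2+|x|^2-g(q).
\]
The function $t$ has no critical points elsewhere. Its descending discs are those of $-g$, lying in $Z\times\{0\}$, so its handles are those of $Z$ thickened by $D^{k+1}$. Thus the immersed cobordism is $W(L,Z)$.

A vertical pair has the form $(t,b,\pm s)$ with $s\neq0$. The values of $z$ differ on it, and the quotient in \eqref{eq:vertical} is $\frac32\,\partial_th_t/s^2\geq0$.

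\smallskip
\textbf{Step 2.} \emph{Straightening the two sheets.}
Over $\Omega=\{h_T>0\}$, the upper end consists of the graphs of $\pm d(\frac23h_T^{3/2})$. Choose $\psi:(0,\infty)\to(0,\infty)$ with $\psi'>0$, such that $\psi(v)\leq\frac43v^{3/2}$ with equality near $0$, and $\psi(v)=v$ for $v\geq1$. Choose a non-increasing function $\chi_1$ equal to $1$ on $(-\infty,R]$ and to $0$ near $+\infty$. On $\Omega$ put
\[
H=\chi_1(g)\,\psi(h_T)+(1-\chi_1(g))\,\tfrac43h_T^{3/2}.
\]
Then $H>0$, and $H=\frac43h_T^{3/2}$ outside a compact subset of $\Omega$. We have $dH=\psi'(h_T)\,dh_T$ where $g\leq R$, and $\partial_rH>0$ where $g\geq R$. Hence $\Crit(H)=\Crit(g)\times\{0\}$.

On $B_R=\{|g|\leq R,\ |x|\leq R\}\subset B$ we have $h_T\geq1$, so $H=T+g-|x|^2$ there. Choose a function $z_-$ on $\Omega$ that vanishes on $B_R$ and equals $-\frac23h_T^{3/2}$ outside a compact set, and put $z_+=z_-+H$.

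Interpolate linearly from the functions $\pm\frac23h_T^{3/2}$ to $z_\pm$, and take the graphs of their differentials. The difference of the two functions stays positive, so this is a Legendrian isotopy. At its end all double points lie in $X_R$. The part of the Lagrangian in $X_R$ is exactly $(S_-\cup S_+)\cap X_R$, with primitive $0$ on $S_-$ and $T+g-|x|^2$ on $S_+$.

\smallskip
\textbf{Step 3.} \emph{Separating the sheets.}
Apply $\Phi_\mu$ to the sheet $S_+\cap X_R$ and keep the rest fixed. The double points at time $\mu$ are the points of $\Phi_\mu(S_+)\cap S_-$. At each of them the primitives differ by $T+f_\mu>0$. This is therefore a Legendrian isotopy, and it ends at an embedding.

\smallskip
Concatenate the cobordism of Step 1 with the traces of Steps 2 and 3. The traces are products, so the result is still diffeomorphic to $W(L,Z)$. It satisfies the hypotheses of Lemma \ref{lem:rescale}, which finishes the proof.\qed

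\section{Stable Morse theory and the Main Theorem}\label{sec:morse}
A function is \emph{removable} if it agrees outside a compact set with a function that has no critical points. In our examples the fundamental group prevents the critical points of $g$ from cancelling. The main result of this section says that it suffices to cancel them after a stabilization of the sign opposite to the one in $S_+$.

\begin{proposition}\label{prop:shear}
If $g+|x|^2$ is removable on $Z^\circ\times\R^k$, then $W(L,Z)$ is diffeomorphic, relative to $L$, to an exact Lagrangian cobordism in the Weinstein manifold $M$ of Lemma \ref{lem:model}.
\end{proposition}

\begin{proof}
Let $G$ be a removable function on a manifold, and let $G'$ be a compactly supported modification of $G$ without critical points. Fiberwise translation by $\mu\,d(G'-G)$ is a Hamiltonian isotopy that moves $\graph dG$ off the zero section. After a cut-off in the fibers it has compact support.

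The symplectomorphism
\[
\sigma(q,p,x,\xi)=(q,p,x+\xi,\xi)
\]
of $T^*B$ fixes $S_-$ pointwise. It sends $S_+=\{(q,dg,x,-2x)\}$ to
\[
\{(q,dg,-x,-2x)\}=\graph d(g+|x|^2).
\]
Take the isotopy above for $G=g+|x|^2$ and conjugate it by $\sigma$. This gives the isotopy required in Theorem \ref{thm:criterion}.
\end{proof}

\subsection{Cancellation with compact support}
We use the classical cancellation theorem in the following form.

\begin{lemma}\label{lem:cancel}
Let $f$ be a Morse function on a connected $\nu$-manifold $N$. Assume that it has finitely many critical points, of index $i$ below a regular level $N_c$ and of index $i+1$ above it. Assume that it has a complete gradient-like field such that $f$ is unbounded on every half-trajectory that does not converge to a critical point. Then $f$ is removable in each of the following cases.
\begin{enumerate}
\item After an isotopy in $N_c$, the descending and ascending spheres are matched in pairs, each pair meets transversely in one point, and there are no other intersections.
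\item We have $i=3$ and $\nu\geq7$, and the Morse differential over $\Z[\pi_1N]$ is the identity matrix.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $a<b$ with all critical values in $(a,b)$. In case (1) the isotopy can be taken with compact support. Take a large compact codimension zero submanifold of $f^{-1}(a)$. The trajectories leaving it, together with the ascending manifolds of the critical points, fill a compact region $E\subset f^{-1}[a,b]$. If the submanifold is large enough, $E$ is a cobordism with product sides that contains all the critical points and the support of the isotopy.

By handle cancellation \cite[Section 5]{Mi1}, $E$ is a product relative to its bottom and its sides. So $f|_E$ can be replaced by a function without critical points that agrees with $f$ near $\partial E$.

In case (2), $N$ is homotopy equivalent to $f^{-1}[a,b]$, which is obtained from a collar of $N_c$ by attaching handles of index $4$ and $\nu-3$. Hence $\pi_1(N_c)\cong\pi_1(N)$. All the spheres have dimension and codimension at least $3$ in $N_c$. The Whitney trick then reduces this case to case (1).
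\end{proof}

\subsection{Proof of the Main Theorem}
Mazur \cite{Maz} constructed a compact contractible $4$-manifold, with exactly one handle of each index $0$, $1$ and $2$, whose boundary $Y$ is not simply connected. Let $Z$ be the complement of its $0$-handle, so that $Y'=S^3$. We choose $g$ with one critical point of index $1$ and one of index $2$. Put $k=n-4\geq1$ and $L=Y\times S^{k+1}$.

We claim that $g+|x|^2$ is removable; this is Mazur's argument that his manifold becomes a ball when multiplied by an interval. The critical points have indices $1$ and $2$. The level between them is obtained from $S^3\times\R^k$ by an orientable $0$-surgery. It has dimension at least $4$, and its fundamental group is infinite cyclic, generated by a circle that meets the ascending sphere transversely once.

Since Mazur's manifold is acyclic, the descending circle has algebraic intersection number $\pm1$ with the ascending sphere. So it is homotopic to this generating circle, and hence isotopic to it. Lemma \ref{lem:cancel}(1) proves the claim.

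By Proposition \ref{prop:shear}, $W=W(L,Z)$ is an exact Lagrangian cobordism from $L_0=L$ to some $L_1$. We have $\pi_1(L_0)=\pi_1(Y)\neq1$, whereas
\[
\pi_1(W)=\pi_1(L)*_{\pi_1(Y)}\pi_1(Z)=1 .
\]
The handles of $W$ on $L_0$ have indices $2$ and $3$. The dual handles on $L_1$ have indices $n-1$ and $n-2\geq3$, so $\pi_1(L_1)=1$.

Finally, $H^*(W,L;\Z/2)=H^*(Z,Y;\Z/2)=0$, and $L$ is orientable and spin. Hence so is $W$. The ends of a suspension are diffeomorphic, so $W$ is not Hamiltonian isotopic to one.\qed

\section{The plus construction}\label{sec:plus}
A \emph{plus cobordism} on $L$ is a cobordism $(W;L,L^+)$ for which $L^+\hookrightarrow W$ is a simple homotopy equivalence. Put $\pi=\pi_1(W)$. By duality, the handle complex $C_*(W,L;\Z[\pi])$ is acyclic with zero Whitehead torsion.

Acyclicity says in particular that the preimage of $L$ in the universal cover of $W$ is connected and has $H_1=0$. So $\pi_1(L)\to\pi$ is surjective and its kernel is perfect. We call this the \emph{kernel} of $W$. It is finitely normally generated, because $\pi$ is finitely presented. Plus cobordisms are the manifold form of the plus construction of Kervaire and Quillen; see \cite{GT}.

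\subsection{Main results of the section}
\begin{theorem}\label{thm:plus}
Let $L$ be a closed connected manifold of dimension $n\geq7$, and let $W_0,W_1$ be plus cobordisms on $L$. There is a Weinstein manifold $M\supset L$ in which $W_0$ and $W_1$ are both realized as exact Lagrangian cobordisms starting at $L$. Consequently, $W_0\cup_LW_1$ is an exact Lagrangian cobordism between their other ends. No orientability or spin condition is needed.
\end{theorem}

In the other direction we use the following result.

\begin{theorem}[Su\'arez \cite{Su}]\label{thm:rigid}
Let $(W;L_0,L_1)$ be an orientable, spin, exact Lagrangian cobordism with vanishing Maslov class. Then for $i=0,1$ the complex $C_*(W,L_i;\Z[\pi_1W])$ is acyclic with zero Whitehead torsion.
\end{theorem}

This combines three statements of \cite{Su}, none of which has a hypothesis on fundamental groups. The proof of Proposition 2.4 there identifies the complex with the Floer complex of $W$ and a perturbation of $W$. That perturbation can be displaced from $W$ by a horizontal isotopy. Theorem 2.1 there gives acyclicity, and Theorem 4.1 there gives the invariance, and hence the vanishing, of the torsion.

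\subsection{Plus cobordisms in codimension two}
The next two lemmas are standard handle theory (compare \cite{GT}). We prove them in the form that we need.

\begin{lemma}\label{lem:Y}
Let $L$ be a closed connected $n$-manifold, and let $c\in\{2,3\}$ with $n-c\geq5$. Then $L$ contains two disjoint closed submanifolds of codimension $c$ with trivial normal bundles, whose inclusions are $2$-connected.
\end{lemma}

\begin{proof}
Take a handle decomposition of $L$ with one $0$-handle. The union of the handles of index at most $2$ has the form $N\times D^{c-1}$, where $N$ is a handlebody of dimension $d=n-c+1\geq6$ with handles of the same indices.

This follows by induction. The attaching spheres have dimension $j\leq1$. By general position they can be isotoped into the boundary of the part of $N\times\{0\}$ already built. Their framings destabilize because $\pi_jO(d-j-1)\to\pi_jO(n-j-1)$ is onto.

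The inclusion $N\to L$ is $2$-connected. So is $\partial N\to N$, because the dual handles have index at least $d-2\geq4$. Take $\partial N\times\{a\}$ for two interior points $a$ of $D^{c-1}$.
\end{proof}

\begin{lemma}\label{lem:Z}
Let $n\geq7$, let $Y\subset L$ be as in Lemma \ref{lem:Y} with $c=2$, and let $P\subset\pi_1(L)$ be a perfect, finitely normally generated, normal subgroup. Put $\pi=\pi_1(L)/P$.
\begin{enumerate}
\item There is a cobordism $Z$ on $Y$ with $\pi_1(Z)=\pi$, built from $2$- and $3$-handles whose boundary matrix over $\Z[\pi]$ is the identity.
\item The cobordism $W(L,Z)$ is a plus cobordism with kernel $P$.
\item Every plus cobordism $W$ on $L$ with kernel $P$ is diffeomorphic to $W(L,Z)$ relative to $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Attach $2$-handles to $Y\times[0,1]$ along loops that normally generate $P$. These loops preserve orientation, because $P$ is perfect. Call the result $Z'$.

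Since $H_1(Y;\Z[\pi])=H_1(P)=0$, the basis of $H_2(Z',Y;\Z[\pi])$ given by the handles lifts to $H_2(Z';\Z[\pi])=\pi_2(Z')$. As $\dim Y\geq5$, the lifts are represented by disjoint embedded spheres in the upper boundary of $Z'$. Changing the framing of the $j$th handle changes the value of $w_2$ on the $j$th class and on no other. So we can assume that the spheres have trivial normal bundles. Attach $3$-handles along them.

(2) The cobordism $W'=W(L,Z)$ has fundamental group $\pi$ and the same handle complex as $Z$. Its dual handles have index at least $3$, so its upper end $L'$ also has fundamental group $\pi$. By duality, $L'\hookrightarrow W'$ is a simple homotopy equivalence.

(3) The cohomology of $(W',L)$ vanishes with coefficients in any $\Z[\pi]$-module. The identity of $L$ extends over the $2$-handles to a map into $W$, and therefore, by obstruction theory, to a map $W'\to W$. For the same reason this map is covered by a bundle isomorphism $TW'\to TW$ extending the identity along $L$.

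By the Smale--Hirsch theorem \cite{EM}, the map is homotopic relative to $L$ to an immersion. The spine of $W'$ is the union of $L$ with cells of dimension at most $3$, and $\dim W\geq8$. So a generic such immersion is injective on the spine. Shrinking $W'$ towards its spine gives an embedding $W'\subset W$ relative to $L$.

The closure of the complement is a cobordism from $L'$ to $L^+$. By general position it has fundamental group $\pi$, as do both of its ends. Its relative complex is $C_*(W,W';\Z[\pi])$. This is acyclic with zero torsion, because the complexes of $(W,L)$ and $(W',L)$ are. By the s-cobordism theorem \cite{Mi2} the complement is a product, so $W\cong W'$ relative to $L$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:plus}, \ref{thm:class} and \ref{thm:groups}}
\begin{proof}[Proof of Theorem \ref{thm:plus}]
By Lemmas \ref{lem:Y} and \ref{lem:Z} we can write $W_i=W(L,Z_i)$ with $k=1$, where the submanifolds $Y_0,Y_1\subset L$ are disjoint. Choose $g$ on $Z_i^\circ$ so that $-g$ induces the handles of Lemma \ref{lem:Z}(1).

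The function $-(g+x^2)$ on the $n$-manifold $Z_i^\circ\times\R$ has critical points of indices $3$ and $4$, and its Morse differential is the identity matrix. It is removable by Lemma \ref{lem:cancel}(2). So Proposition \ref{prop:shear} realizes $W_i$, and by Lemma \ref{lem:model} one pair $(M,L)$ serves for both.

Reverse $W_0$ by $(t,\tau)\mapsto(1-t,-\tau)$ and concatenate it with $W_1$. The union is exact because $L$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
If $L_1\hookrightarrow W$ is a simple homotopy equivalence, then $W$ is a plus cobordism on $L_0$. Theorem \ref{thm:plus} and Remark \ref{rem:maslov} then apply.

Conversely, suppose that $W$ is realized. By Theorem \ref{thm:rigid}, $\pi_1(L_1)\to\pi_1(W)$ is surjective, and so it is an isomorphism. The same theorem then says that $L_1\hookrightarrow W$ is a homology equivalence on universal covers, with zero torsion.
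\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
The condition is necessary by Theorem \ref{thm:rigid} and the argument at the beginning of this section.

For the converse, let $P_i$ be the kernel of $G_i\to\pi$. The fiber product $G_0\times_\pi G_1$ is finitely generated, by lifts of generators of $G_0$ and $G_1$ together with normal generators of $P_0\times1$. Let $F$ be a finitely generated free group mapping onto it, and put $N_i=\ker(F\to G_i)$. Each $N_i$ is finitely normally generated, and $F/N_0N_1=\pi$.

The group $N_i/(N_0\cap N_1)\cong P_{1-i}$ is perfect. So each of the finitely many normal generators of $N_i$ is the product of an element of $[N_i,N_i]$ and an element of $N_0\cap N_1$. Let $\Gamma$ be the quotient of $F$ by these finitely many elements of $N_0\cap N_1$, for $i=0$ and $i=1$. Then $\Gamma$ is finitely presented. The kernels of the surjections $\Gamma\to G_i$ are perfect, and the pushout of these surjections is $\pi$.

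Choose a closed orientable spin manifold $L$ of dimension at least $7$ with $\pi_1(L)=\Gamma$. By Lemma \ref{lem:Z} there are plus cobordisms $W_0,W_1$ on $L$ with these two kernels. By Theorem \ref{thm:plus}, $W=W_0\cup_LW_1$ is an exact Lagrangian cobordism, and by van Kampen's theorem it has the required groups. It is orientable and spin because $H^*(W,L;\Z/2)=0$. Its Maslov class vanishes by Remark \ref{rem:maslov}.
\end{proof}

\section{Spin structures and signs}\label{sec:spin}
In this section we prove Theorem \ref{thm:spin}. We let the shear of Proposition \ref{prop:shear} vary along a circle, so that the stabilization is twisted by a M\"obius bundle. This reverses the signs of some gradient lines. To cancel those lines, the two sheets must be graphical over a disc bounded by the circle, and arranging this uses a sphere on which $w_2$ is non-zero.

\subsection{Setting}
Let $L$ and $D=I+2D'$ be as in Theorem \ref{thm:spin}, and put $\pi=\pi_1(L)$ and $k=2$. Take $Y\subset L$ from Lemma \ref{lem:Y} with $c=3$. Then $\dim Y\geq6$ and $\pi_1(Y)=\pi$, and there is an embedded $2$-sphere $\Sigma\subset Y$ on which $w_2(Y)$ is non-zero.

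Choose a $2$-complex $K\subset Y$ with $\pi_1(K)\cong\pi$, and an embedded disc $\Delta\subset Y$ that meets $K$ only in one point of $\partial\Delta$. We take both disjoint from $\Sigma$. Put
\[
K_0=K\cup\partial\Delta,\qquad K_1=K\cup\Delta .
\]
Then $\pi_1(K_0)=\pi*\langle\gamma\rangle$, where $\gamma$ is the class of $\partial\Delta$, and $\pi_1(K_1)=\pi$.

A unit conormal field along $\Sigma$ is an isotropic sphere in the unit cotangent bundle of $Y$. Its conformal symplectic normal bundle is the complexification of a real bundle over $S^2$, and so is trivial. Attach a Weinstein $3$-handle along it, complete, and multiply by $\C^2$. Call the resulting Weinstein manifold $U$.

The manifold $U$ contains $T^*Y\times\C^2$ as an open set invariant under the Liouville flow, and $\Sigma$ is null-homotopic in $U$. For $S\subset Y$ write $U_S=T^*Y|_S\times\C^2$. If $S$ is closed and disjoint from $\Sigma$, then $U_S$ is closed in $U$.

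\subsection{The twisted shear}
Let $\vartheta$ be a map from a neighborhood of $K_0$ to $\R/2\pi\Z$ that is constant on $K$ and has degree one on $\partial\Delta$. The vector $\ell=(\cos\frac\vartheta2,\sin\frac\vartheta2)$ is defined up to sign. Near $K_0$ put
\begin{equation}\label{eq:AQ}
A(y,\xi)=\tfrac12\langle\xi,\ell\rangle^2,\qquad Q(y,x)=2\langle x,\ell\rangle^2-|x|^2 .
\end{equation}
Thus $Q$ is positive on the line spanned by $\ell$ and negative on its orthogonal complement. Extend $A$ and $Q$ arbitrarily to families of quadratic forms on $\R^2$ parametrized by $Y$. The symplectomorphism
\[
\sigma_A(y,p,x,\xi)=(y,\;p-d_yA,\;x+\partial_\xi A,\;\xi)
\]
fixes the zero section pointwise. Define two Lagrangians in $U$ by
\[
F=Y\times\{\xi=-2x\},\qquad F'=\sigma_A^{-1}(\graph dQ).
\]
Both contain $Y\times\{0\}$, and both are invariant under the Liouville flow.

They coincide wherever \eqref{eq:AQ} holds. Indeed, $\sigma_A$ sends $(y,0,x,-2x)$ to a point whose $\R^2$-coordinate is $x'=x-2\langle x,\ell\rangle\ell$. Since $\langle\ell,d\ell\rangle=0$, its momenta are
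\begin{equation}\label{eq:check}
-4\langle x,\ell\rangle\langle x,d\ell\rangle=d_yQ(y,x'),\qquad -2x=\partial_xQ(y,x').
\end{equation}

\begin{lemma}\label{lem:twist}
There is a Hamiltonian isotopy $\varphi_\mu$ of $U$, with compact support disjoint from $U_{K_0}$, such that $\varphi_1(F)$ coincides with $F'$ near $K_1\times\{0\}$.
\end{lemma}

\begin{proof}
Let $\Delta'\subset Y$ be either $\Delta$ or an embedded connected sum of $\Delta$ with $\Sigma$, with interior disjoint from $K_0$. Near $\partial\Delta$ we have $\Delta'=\Delta$ and $F=F'$.

We want to extend the identity near $\partial\Delta$ to a diffeomorphism from a neighborhood $N$ of $\Delta'$ in $F$ onto a neighborhood of $\Delta$ in $F'$. The only obstruction is the difference between the two normal framings of $\partial\Delta$ given by the discs. It lies in $\pi_1O(n-3)=\Z/2$. It is different for the two choices of $\Delta'$, because $w_2$ is non-zero on $\Sigma$. We make the choice for which it vanishes.

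We now have two Lagrangian embeddings $i_0,i_1:N\to U$ that agree near $\partial\Delta$, the first into $F$ and the second into $F'$. They are homotopic relative to a neighborhood of $\partial\Delta$, because $\Sigma$ is null-homotopic in $U$. Since $\pi_2$ of the unitary group vanishes, this homotopy is covered by a relative homotopy of Lagrangian tangent maps.

By the relative one-parameter h-principle of Gromov and Lees \cite{EM}, $i_0$ and $i_1$ are joined by Lagrangian immersions $i_\mu$ that are constant near $\partial\Delta$. The cohomological condition in that theorem holds because the Liouville form vanishes on both Lagrangians and $H^1(\Delta',\partial\Delta';\R)=0$.

The trace of the disc has dimension $3$, whereas $\dim U=2n-2\geq16$ and $U_{K_0}$ has codimension at least $4$. After a generic perturbation, each $i_\mu$ is therefore injective on $\Delta'$ and maps its interior into $U\setminus U_{K_0}$. After shrinking $N$, the $i_\mu$ are embeddings.

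The closed one-forms $\omega(\partial_\mu i_\mu,di_\mu\,\cdot)$ vanish near $\partial\Delta$, so they have primitives that vanish near $\partial\Delta$. Extend these primitives to Hamiltonians on $U$ supported near the moving part of $i_\mu(\Delta')$. The resulting isotopy has support disjoint from $U_{K_0}$, and $\varphi_1\circ i_0=i_1$ near $\Delta'$. Since $\varphi_1(F)$ is a submanifold, it coincides with $F'$ near $\Delta$. Near $K$ we have $\varphi_1=\mathrm{id}$ and $F=F'$.
\end{proof}

Choose open regular neighborhoods $Y_0\subset Y_1$ of $K_0$ and $K_1$, with closures disjoint from $\Sigma$. We take them so small that:
\begin{itemize}
\item $\varphi_1(F)=F'$ near $\overline{Y_1}\times\{0\}$;
\item \eqref{eq:AQ} holds over $Y_0$;
\item the support of $\varphi$ is disjoint from $U_{Y_0}$.
\end{itemize}
Conjugating $\varphi_\mu$ by the Liouville flow preserves the last property. By such a conjugation we can make $\varphi_1(F)$ coincide with $F'$ near any prescribed compact subset of $U_{Y_1}$.

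\subsection{The cobordism and its model}
In a product cobordism on $Y$, introduce over $Y_0$ a collection of $e$ cancelling pairs of indices $(2,3)$ and $e$ cancelling pairs of indices $(3,4)$. Slide the $3$-handles of the second kind over those of the first kind, staying over $Y_0$, until their boundary matrix over $\Z[\pi_1Y_0]=\Z[\pi*\langle\gamma\rangle]$ is
\[
\widetilde D=I+(1+\gamma)D' .
\]
Let $Z$ consist of the $2$-handles and the slid $3$-handles, and let $Z^c$ consist of the remaining handles. Thus $Z\cup Z^c$ is a product.

All of this takes place over the interior of a compact set $Y_*\subset Y_0$. So we can assume that $Z^\circ$ contains $(Y\setminus Y_*)\times\R$, with $g=r$ there. For $j=0,1$ put
\[
Z_j=Z^\circ\setminus\big((Y\setminus Y_j)\times\R\big).
\]
The $2$-handles are attached trivially, so $\pi_1(Z_0)=\pi*\langle\gamma\rangle$ and $\pi_1(Z_1)=\pi$. Define
\[
X=T^*B\;\cup\;\big((U\setminus U_{Y_*})\times T^*\R\big),
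\]
where the two pieces are glued along $U_{Y\setminus Y_*}\times T^*\R$.

\begin{lemma}\label{lem:model2}
The manifold $X$ is a model for $(L,Z)$.
\end{lemma}

\begin{proof}
The function $x$ is defined on all of $U$, and $g$ extends as $r$.

Inserting a collar between $Z$ and $Z^c$ does not change the fact that their union is a product relative to $Y$ and to the part outside $Y_*$. So for each $T$ the set $\{g>-T\}\subset Z^\circ$ embeds in $Y\times\R$ by a map that is the identity on $Y\times[0,\infty)$ and outside $Y_*$, and that sends the remaining points into $Y_*\times(-\infty,0)$. The cotangent lift of this map extends by the identity to an exact embedding of $\{g>-T\}\subset X$ in $U\times T^*\R$. In particular, $X$ is Hausdorff.

Now argue as in Lemma \ref{lem:model}, with $\widehat X=U\times T^*\R$ and $\Lambda=Y\times\R^2\times T_0^*\R$. The change of coordinates \eqref{eq:straighten} is defined on all of $\widehat X$.
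\end{proof}

\subsection{Proofs of Theorem \ref{thm:spin} and Corollary \ref{cor:spin}}
\begin{proof}[Proof of Theorem \ref{thm:spin}]
We displace $S_+$ from $S_-$ in $X$.

\smallskip
\textbf{Step 1.} \emph{A removable function.}
Extend $\vartheta$ to $Z_0$, using the projection to $Y_0$ given by the product structure of $Z\cup Z^c$. Define $A$ and $Q$ over $Z_0$ by \eqref{eq:AQ}. Over $(Y_1\setminus Y_*)\times\R$, pull them back from $Y_1$. The two definitions agree on the overlap.

Consider $G=g+Q$ on $Z_1\times\R^2$. Over $Z_0$ the form $Q$ is non-degenerate, and outside $Y_*$ we have $\partial_rG=1$. Hence $\Crit(G)=\Crit(g)\times\{0\}$.

Let $v$ be a complete gradient-like field for $g$ that induces the given handles and equals $\partial_r$ outside $Y_*$. Over $Z_0$, lift it by the flat orthogonal connection that preserves the splitting $\R^2=\R\ell\oplus\ell^\perp$. Outside $Y_*$, lift it as $\partial_r$. Add the vertical field $\eta\cdot(x_\ell-x_{\ell^\perp})$, where $x_\ell$ and $x_{\ell^\perp}$ are the two components of $x$, and $\eta\geq0$ is a cut-off function equal to $1$ over $Y_*$ and supported over $Y_0$.

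The resulting field is complete, and the derivative of $G$ along it is $dg(v)+2\eta|x|^2$. Its negative therefore satisfies the hypothesis of Lemma \ref{lem:cancel} for $-G$.

The descending manifolds of $-G$ are the total spaces of the line bundle $\R\ell$ over those of $-g$. So the critical points have indices $3$ and $4$. The connecting trajectories are those of $-g$, with signs twisted by the orientation character of $\R\ell$. This character is trivial on $\pi$ and equals $-1$ on $\gamma$. Moreover, $\gamma$ is trivial in $\pi_1(Z_1)=\pi$. Thus the Morse differential of $-G$ over $\Z[\pi]$ is obtained from $\widetilde D$ by substituting $-1$ for $\gamma$, and it equals $I$. By Lemma \ref{lem:cancel}(2), $G$ is removable.

Define $\sigma_A$ on $T^*(Z_1\times\R^2)$ by the same formula as before, and put $S'=\sigma_A^{-1}(\graph dG)$. As in Proposition \ref{prop:shear}, there is a Hamiltonian isotopy $\Psi_\mu$ with compact support $\Theta\subset T^*(Z_1\times\R^2)$ such that
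\[
\Psi_1(S')\cap S_-=\emptyset .
\]
Necessarily $\Theta$ contains $\Crit(g)\times\{0\}$. By \eqref{eq:check}, $S'=S_+$ over $Z_0$. Over $(Y_1\setminus Y_*)\times\R$ we have $S'=F'\times\{p_r=1\}$.

\smallskip
\textbf{Step 2.} \emph{Moving $S_+$ to $S'$ near $\Theta$.}
Outside $Y_*$ we have $S_+=F\times\{p_r=1\}$, and $S_-\subset\{p_r=0\}$. The part of $\Theta$ that does not lie over $Z_0$ is contained in $\Theta'\times T^*\R|_J$, for a compact set $\Theta'\subset U_{Y_1}$ and a compact interval $J$. Conjugate $\varphi_\mu$ by the Liouville flow so that $\varphi_1(F)=F'$ near $\Theta'$. Let $\kappa_\mu$ be the compactly supported Hamiltonian that generates the conjugated isotopy.

Choose a compactly supported function $\rho:\R\to[0,1]$, equal to $1$ near $J$, with $|\rho'|\cdot\max|\kappa|\leq\frac12$. The Hamiltonian $\rho(r)\kappa_{\mu\rho(r)}$ vanishes over $Y_0$, so it extends by zero to $X$. Its flow is
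\[
\Phi'_\mu(a,r,p_r)=\Big(\varphi_{\mu\rho(r)}(a),\;r,\;p_r-\mu\rho'(r)\,\kappa_{\mu\rho(r)}\big(\varphi_{\mu\rho(r)}(a)\big)\Big),\qquad a\in U .
\]
It moves only a compact part of $S_+$, so we can cut it off to have compact support without changing its effect on $S_+$.

The Lagrangian $\Phi_1'(S_+)$ equals $S_+$ over $Z_0$, and it satisfies $p_r\geq\frac12$ everywhere else. So it meets $S_-$ only in $\Crit(g)\times\{0\}\subset\Theta$. It also coincides with $S'$ near $\Theta$. It follows that $\Psi_1\Phi_1'(S_+)$ is disjoint from $S_-$.

\smallskip
\textbf{Step 3.} \emph{Conclusion.}
By Lemma \ref{lem:model2} and Theorem \ref{thm:criterion}, $W(L,Z)$ is an exact Lagrangian cobordism. Its $2$-handles are attached trivially and its dual handles have index at least $3$, so both inclusions are isomorphisms on $\pi_1$. Since $\gamma$ is trivial in $L$, its boundary matrix is obtained from $\widetilde D$ by substituting $1$ for $\gamma$. This is $I+2D'=D$.
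\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spin}]
For (1), take $L=\C P^2\times S^{n-4}$ and $D=(d)$.

For (2), take $L=\C P^2\times N$, where $N$ is a closed orientable manifold of dimension $n-4\geq5$ with fundamental group $\Z/5=\langle a\rangle$. The unit $u=a+a^{-1}-1$ of $\Z[\Z/5]$ has infinite order in the Whitehead group \cite{Mi2}. Its reduction modulo $2$ is a unit of a finite ring, so $u^j\equiv1\pmod2$ for some $j>0$. Take $D=(u^j)$. The resulting cobordism is an h-cobordism with torsion $\pm j[u]\neq0$.
\end{proof}

\end{document}
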